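\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{question}{Question}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1.}\ }
\newcommand{\qed}{\par\hfill$\Box$\par\vskip 5pt}
\title{Conformally invariant integral equations on spaces of matrices:
the method of log-convex extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

For $0<\lambda<n$ and $q=\frac{2n}\lambda$, consider
\begin{equation}
u(x)=\int_{\R^n}\frac{u(y)^{q-1}}{|x-y|^\lambda}\,dy,\qquad x\in\R^n.
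\label{lieb}
\end{equation}
This is the Euler-Lagrange equation of the conformally invariant
Hardy-Littlewood-Sobolev inequality. Lieb \cite{Lieb} found the maximizers
and asked about the uniqueness of solutions. By the work of Chen, Li and Ou
\cite{CLO} and of Y.Y. Li \cite{Li}, every positive solution in $L^q_{loc}$
has the form $(a+b|x-\bar x|^2)^{-\lambda/2}$. For $\lambda=n-2$ this goes
back to Gidas, Ni and Nirenberg \cite{GNN} and to Caffarelli, Gidas and
Spruck \cite{CGS}. These proofs use moving planes or moving spheres.
Solutions with a singularity at the origin were recently classified in
\cite{Del}.

Li proposed in \cite{Li} to find as many conformally invariant integral
equations as possible which have this uniqueness property. There is a natural
supply of candidates: the Riesz potential is a Knapp-Stein intertwining
operator of the M\"obius group, and other simple Lie groups have such operators
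too. On the Heisenberg group the maximizers were found by Frank and Lieb
\cite{FL}, and the solutions of the second order equation by Jerison and Lee
\cite{JL} and J. Li \cite{JLi}. On real projective space, Milman, Shabelman and
Yehudayoff \cite{MSY} solved the uniqueness problem for the Radon transform;
see also \cite{Lin}. We know of no uniqueness theorem in the literature for
the spaces of matrices, which are the basic examples of higher rank. In this
paper we prove one for all real, complex and quaternionic Grassmannians, and
for all exponents for which the singular kernel is locally integrable.

Let $\F$ be $\R$, $\mathbb C$ or $\mathbb H$, and let $\delta=\dim_\R\F$.
Vectors are columns and scalars act on the right. The determinant of a
Hermitian matrix is the product of its eigenvalues. For $\F=\mathbb H$ this is
the Moore determinant, which is a polynomial and obeys the usual rules for
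congruences and Schur complements, see \cite{Al}. For any matrix $x$ we write
$\langle x\rangle=\det(x^*x)^{1/2}$, and $|\det x|=\langle x\rangle$ if $x$ is
square. On the space $M_k(\F)$ of $k\times k$ matrices, consider
\begin{equation}
u(x)=\int_{M_k(\F)}\frac{u(y)^{q-1}}{|\det(x-y)|^\lambda}\,dy,
\qquad q=\frac{2\delta k}\lambda .
\label{mat}
\end{equation}
The kernel is locally integrable exactly when $\lambda<\delta$. The equation
is invariant under the conformal maps $x\mapsto(ax+b)(cx+d)^{-1}$ of
$M_k(\F)$. For $k=1$ it is (\ref{lieb}) in dimension $1$, $2$ or $4$.

\begin{thm}
For $k\ge1$ and $0<\lambda<\delta$, let $u\in L^q(M_k(\F))$ be a positive
solution of (\ref{mat}). Then
$$
u(x)=\det\big(A+(x-\bar x)^*B(x-\bar x)\big)^{-\frac\lambda2}
$$
for some $\bar x\in M_k(\F)$ and some positive definite $A$ and $B$. Such a
function is a solution if and only if $\det A\det B$ has a certain value
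depending only on $\F$, $k$ and $\lambda$.
\label{thmA}
\end{thm}

Theorem \ref{thmA} is a special case of a result for a system. For $k,m\ge1$
and $n=k+m$, let $X$ and $Y$ be the Grassmannians of $k$-planes and of
$m$-planes in $\F^n$, with their invariant probability measures. If the
columns of $x$ and $y$ are orthonormal bases of $E\in X$ and $F\in Y$, set
$[E,F]=|\det(x,y)|$. For $\re z<\delta$,
\begin{equation}
\gamma(z):=\int_Y[E,F]^{-z}dF=\prod_{j=0}^{k-1}
\frac{\Gamma(\frac{\delta(k-j)-z}2)\,\Gamma(\frac{\delta(n-j)}2)}
{\Gamma(\frac{\delta(k-j)}2)\,\Gamma(\frac{\delta(n-j)-z}2)},
\label{gamma}
\end{equation}
see \cite{OP}. Consider
\begin{equation}
u(E)=\int_Y\frac{v(F)^{r-1}}{[E,F]^\lambda}\,dF,\qquad
v(F)=\int_X\frac{u(E)^{r-1}}{[E,F]^\lambda}\,dE.
\label{sys}
\end{equation}
When $r=\frac{\delta n}\lambda$, this system is invariant under $SL(n,\F)$.

\begin{thm}
Let $0<\lambda<\delta$, $q=\frac{\delta n}\lambda$, $r>2$ and
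$\max(k,m)\le r\le q$. Let $u\in L^r(X)$ and $v\in L^r(Y)$ be positive
functions satisfying (\ref{sys}).

(i) If $r=q$, then for some positive definite $H$ with $\det H=1$,
$$
u(E)=\gamma(\lambda)^{-\frac1{q-2}}\det(x^*Hx)^{-\frac\lambda2},\qquad
v(F)=\gamma(\lambda)^{-\frac1{q-2}}\det(y^*Hy)^{-\frac\lambda2}.
$$
All these pairs are solutions.

(ii) If $r<q$, then $u$ and $v$ are constant.
\label{thmB}
\end{thm}

Since $q>n$, part (i) holds for all $k$, $m$ and $\lambda$. The solutions are
not assumed to be maximizers, or stable, or symmetric. Applied to maximizers,
the theorem gives the analogue of Lieb's inequality.

\begin{cor}
For $0<\lambda<\delta$, $p=\frac{\delta n}{\delta n-\lambda}$ and $f,g\ge0$,
$$
\int_X\int_Y\frac{f(E)g(F)}{[E,F]^\lambda}\,dFdE
\le\gamma(\lambda)\|f\|_{L^p(X)}\|g\|_{L^p(Y)}.
$$
Nonzero $f,g\in L^p$ give equality if and only if they are multiples of
$u^{q-1}$ and $v^{q-1}$, for a pair $(u,v)$ in Theorem \ref{thmB}(i).
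\label{corA}
\end{cor}

For $\F=\R$, $k=1$ and integer $q$, the inequality is due to Adamczak, Paouris,
Pivovarov and Simanjuntak \cite{APPS}. A complex version, also under an
integrality condition, is in \cite{EH}.

For $k\ge2$ the kernel in (\ref{mat}) is infinite on a whole cone, and the
comparison of the kernel with its reflection, on which moving spheres rest, is
not available. We replace it by the following inequality, in which no group
appears. Let $S$ and $S'$ be finite measure spaces. Let $\ell$ and $\ell'$ be
nonzero rows over $\F$, of lengths $k$ and $m$, which are bounded measurable
functions of $(\sigma,\sigma')\in S\times S'$. Let
$w(t)=(1+|t|^2)^{-\nu}$, $\nu\ge0$. Consider positive measurable functions on
$S\times\F^k$ and $S'\times\F^m$ satisfying
\begin{equation}
\begin{split}
u(\sigma,t)&=\int_{S'}\int_{\F^m}
\frac{g(\sigma',s)}{|\ell t-\ell's|^\lambda}\,ds\,d\sigma',\qquad g=wv^{r-1},\\
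v(\sigma',s)&=\int_S\int_{\F^k}
\frac{f(\sigma,t)}{|\ell t-\ell's|^\lambda}\,dt\,d\sigma,\qquad f=wu^{r-1}.
\end{split}
\label{fib}
\end{equation}
The $\ell$-marginal of a function $f(t)$ is the density on $\F$ of the image of
$f(t)dt$ under $t\mapsto\ell t$.

\begin{thm}
Let $0<\lambda<\delta$ and $r\ge\max(k,m)$, and let (\ref{fib}) hold with
$\mathcal E:=\int_S\int wu^r<\infty$. Assume that $f$ and $g$ are continuous in
the second variable and lie between two positive multiples of
$(1+|\cdot|)^{-N}$, where $N>\delta\max(k,m)$. Then
\begin{equation}
\lambda\mathcal E\ge\frac1r\int_S\int_{\F^k}u^r\dv(tw)
+\frac1r\int_{S'}\int_{\F^m}v^r\dv(sw).
\label{virial}
\end{equation}
If equality holds, then for almost every $(\sigma,\sigma')$ the
$\ell$-marginal of $f(\sigma,\cdot)$ and the $\ell'$-marginal of
$g(\sigma',\cdot)$ are even about a common point.
\label{thmC}
\end{thm}

To prove this we regard each marginal as a function on a paraboloid, and extend
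it to the largest log-convex function on the solid paraboloid. The two sides of
(\ref{virial}) are then compared with an integral of these extensions. For
solutions of (\ref{sys}), scaling forces equality.

Drawing rigidity from a variation which has a sign is the strategy of
\cite{MSY}, and a virial identity combined with a one dimensional comparison
underlies the recent proof of the Lane-Emden conjecture \cite{OA}. Those
arguments work with chords of level sets, which we do not use. Lifting to a
paraboloid is a familiar device in discrete geometry \cite{ES}. Formula
(\ref{R}) below is a form of the dimensional reduction of Parisi and Sourlas
\cite{PS}; compare also the extra dimensions in \cite{BC}. Lemma \ref{power} is
of the same type as results on fractional powers in \cite{FH} and \cite{Gr}.

Conformal invariance and positivity of the kernel do not by themselves imply
uniqueness. Let $Q(x)=x_1^2-x_2^2-\cdots-x_n^2$, and consider the conformally
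invariant equation on Minkowski space
\begin{equation}
u(x)=\int_{\R^n}\frac{u(y)^{q-1}}{|Q(x-y)|^\lambda}\,dy,\qquad q=\frac n\lambda.
\label{mink}
\end{equation}

\begin{thm}
For $0<\lambda<1$ and all large $n$, equation (\ref{mink}) has two positive
continuous solutions in $L^q(\R^n)$ with different $L^q$ norms. In particular
they are not conformally equivalent.
\label{thmD}
\end{thm}

Theorem \ref{thmC} is proved in Section 2. Theorem \ref{thmB}, Theorem
\ref{thmA} and Corollary \ref{corA} are deduced from it in Section 3, and
Theorem \ref{thmD} is proved in Section 4. We leave two questions open.

\begin{question}
For $k\ge2$, does Theorem \ref{thmA} hold for $u\in L^q_{loc}(M_k(\F))$, as it
does for $k=1$?
\end{question}

\begin{question}
Is there a similar uniqueness theorem on real symmetric matrices, or on complex
Hermitian matrices?
\end{question}

\section{Proof of Theorem \ref{thmC}}

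For $d\ge1$, let $\Omega_d$ be the convex set of pairs $(t,Z)$, where
$t\in\F^d$ and $Z$ is a Hermitian matrix with $Z\ge tt^*$. We write
$$
\Omega=\Omega_1=\{(b,\zeta)\in\F\times\R\ |\ \rho:=\zeta-|b|^2\ge0\}.
$$
For a function $\Phi$ on $\Omega_d$, set $\Phi^\circ(t)=\Phi(t,tt^*)$. Let $\tr$
denote the real part of the trace. A {\it Gaussian} is a positive multiple of
$$
G(t,Z)=\exp\big(-\tr MZ+2\re\kappa^*t\big),\qquad M>0,\ \kappa\in\F^d.
$$
It is determined by $G^\circ$. If $P$ is a polynomial in the real coordinates of
$(M,\kappa)$, then $P(\partial)$ is the constant coefficient operator in $(t,Z)$
with $P(\partial)G=P(M,\kappa)G$.

Let $\cS_d$ consist of the functions which are smooth within a fixed distance
of $\Omega_d$, and whose derivatives of all orders $\ge0$ are
$O(e^{-\epsilon\tr Z})$ there, for some $\epsilon>0$. Since
$|(t,Z)|\le C(1+\tr Z)$ on $\Omega_d$, a cutoff and the Fourier inversion formula
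give, for $\Phi\in\cS_d$,
$$
\Phi(t,Z)=\int\phi(\omega)\,e^{-\frac\epsilon2\tr Z+i\omega\cdot(t,Z)}d\omega
\quad\mbox{near }\Omega_d,
$$
with $\phi$ a Schwartz function. Therefore {\it it is enough to check the linear
and bilinear identities below on Gaussians.} They extend by analytic
continuation to complexified $(M,\kappa)$ with $\re M>0$, and then to $\cS_d$ by
the Fubini theorem, since differentiation only produces factors of polynomial
growth in $\omega$.

Let $\cL$ be the set of positive, continuous, log-convex functions on $\Omega$
which tend to $0$ as $\zeta\to\infty$. They are strictly decreasing in $\zeta$.
A positive $C^2$ function $A$ is log-convex if and only if
\begin{equation}
(\theta+\partial_h)^2A\ge0\qquad\forall\ \theta\in\R,\ h\in\F\times\R.
\label{lc}
\end{equation}
For $A,B\in\cL$, define $\Theta(A,B)=-\int_\Omega A\,\partial_\zeta B\ge0$.
Integration in $\zeta$ gives
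\begin{equation}
\Theta(A,B)+\Theta(B,A)=\int_\F A^\circ B^\circ .
\label{sum}
\end{equation}
Let $G_1,G_2,\dots$ be the Gaussians on $\Omega$ whose logarithms have rational
coefficients. For $A\in\cL$, set
\begin{equation}
A_j=\Big(\frac1j\sum_{i\le j,\ G_i\le A}G_i^{\,j}\Big)^{\frac1j}.
\label{approx}
\end{equation}
For fixed $j$ only finitely many functions occur in this way. If the sum is not
empty, then $A_j\in\cS_1\cap\cL$, $A_j$ is log-convex on $\F\times\R$, and each
derivative of $A_j$ is bounded by a multiple of $A_j$.

\begin{lem}
(i) For $A\in\cL$, we have $A_j\le A$ and $A_j\to A$ at every point of $\Omega$.

(ii) Let $a$ be continuous on $\F$ and tend to $0$ at infinity, with
$a\ge(1+|b|)^{-C}/C$ for some $C>0$. Then there is $\hat a\in\cL$ such that
$\hat a^\circ=a$, and $A\le\hat a$ for all $A\in\cL$ with $A^\circ\le a$.
\label{env}
\end{lem}

\pf{Lemma \ref{env}}
(i) At an interior point, a supporting affine function of $\log A$ is the
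logarithm of a Gaussian $G\le A$, because $A\to0$ as $\zeta\to\infty$. After
multiplying $G$ by $e^{-\epsilon(1+\zeta)}$, we can perturb its coefficients and
stay below $A$. So $A=\sup\{G_i\ |\ G_i\le A\}$ in the interior. This also holds
on the boundary, since $A$ is continuous and each $G_i$ decreases in $\zeta$.
Part (i) follows.

(ii) Let $\hat a=\sup\{G_i\ |\ G_i^\circ\le a\}$. This is positive, log-convex and
lower semicontinuous, and it has the maximal property by (i). Narrow Gaussians
show that $\hat a^\circ=a$. Since $\hat a(b,\zeta)\le a(b)$, it is continuous up
to the boundary. The same bound, together with
$\hat a(b,|b|^2+\rho)^2\le a(b+\sqrt\rho)\,a(b-\sqrt\rho)$, shows that
$\hat a\to0$ as $\zeta\to\infty$.
\qed

The formula for $\hat a$ shows that it depends measurably on $a$.

Next we extend the heat semigroup to $\Omega$. Let
$p_\tau(b)=(\pi\tau)^{-\delta/2}e^{-|b|^2/\tau}$. Let $\chi_0$ be the unit mass at
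$0$, and let $d\chi_j=\frac{y^{j-1}e^{-y}}{(j-1)!}dy$ on $(0,\infty)$ for $j\ge1$.
For bounded $A$, define
$$
T_\tau A(b,|b|^2+\rho)=e^{-\rho/\tau}\sum_{j\ge0}\frac{(\rho/\tau)^j}{j!}
\iint p_\tau(b-b')A(b',|b'|^2+\tau y)\,d\chi_j(y)\,db'.
$$
Then $T_\tau$ preserves positivity, $T_\tau1=1$, and
$(T_\tau A)^\circ=p_\tau*A^\circ$. The function $T_\tau A$ is smooth, and bounded
pointwise convergence of $A$ implies locally uniform convergence of all
derivatives of $T_\tau A$. A direct calculation gives
\begin{equation}
T_\tau G_{R,c}=G_{R+\tau,c},\qquad
G_{R,c}:=R^{-\delta/2}e^{-(|b-c|^2+\rho)/R}.
\label{heat}
\end{equation}

We claim that $T_\tau\cL\subset\cL$. By (\ref{heat}), $T_\tau$ divides the
constant vector $\nabla\log G_{R,c}$ by $1+\tau/R$. The positive operator
$VA(b,\zeta)=\int A(b,\zeta+\tau y)d\chi_2(y)$ divides $G_{R,c}$ by
$(1+\tau/R)^2$. Thus
$$
(\theta+\partial_h)^2T_\tau A
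=T_\tau V(\theta-\theta\tau\partial_\zeta+\partial_h)^2A
$$
for Gaussians, and so on $\cS_1$. By (\ref{lc}) and Lemma \ref{env}(i),
$T_\tau A$ is log-convex for $A\in\cL$. It tends to $0$, since
$A\le\epsilon+C_\epsilon e^{-\zeta}$ for every $\epsilon>0$. This proves the claim.

We have $|b|^{-\lambda}=\int_0^\infty p_\tau(b)\,d\varpi(\tau)$, where $d\varpi$
is a positive multiple of $\tau^{\frac{\delta-\lambda}2-1}d\tau$. For $B\in\cL$
with $B^\circ\in L^1$, we have $T_\tau B\le C\min(1,\tau^{-\delta/2})$. Hence
$$
\cK B:=\int_0^\infty T_\tau B\,d\varpi(\tau)\in\cL,\qquad
(\cK B)^\circ=|\cdot|^{-\lambda}*B^\circ .
$$

\begin{lem}
Let $A,B\in\cL$, with $A^\circ,B^\circ\in L^1$. Then
$$
\lambda\iint\frac{A^\circ(b)B^\circ(b')}{|b-b'|^\lambda}\,db\,db'
\ge\delta\,\Theta(A,\cK B)+\delta\,\Theta(B,\cK A).
$$
If equality holds, then $A^\circ$ and $B^\circ$ are even about a common point.
\label{edge}
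\end{lem}

\pf{Lemma \ref{edge}}
With derivatives taken in the coordinates $(b_1,\dots,b_\delta,\zeta)$, set
$$
D(A,B)=\sum_{i=1}^\delta\big(A_{b_ib_i}B_{\zeta\zeta}+A_{\zeta\zeta}B_{b_ib_i}
-2A_{b_i\zeta}B_{b_i\zeta}\big).
$$
This is bilinear in the two Hessians, and nonnegative when both are
nonnegative. Let $I(\tau)=\int A^\circ\,(p_\tau*B^\circ)$. For $A,B\in\cS_1$,
\begin{equation}
\delta I+2\tau I'=\delta\,\Theta(A,T_\tau B)+\delta\,\Theta(B,T_\tau A)
+\frac\tau2\int_\Omega\rho\,D(T_{\tau/2}A,T_{\tau/2}B).
\label{ident}
\end{equation}
Indeed, take $A=G_{R,c}$, $B=G_{R',c'}$ and $\Sigma=R+R'+\tau$. Then
$I=(\pi/\Sigma)^{\delta/2}e^{-|c-c'|^2/\Sigma}$, and the three terms on the right
are
$$
\frac{\delta R}\Sigma I,\qquad\frac{\delta R'}\Sigma I,\qquad
\frac{2\tau|c-c'|^2}{\Sigma^2}I,
$$
whose sum is the left side.

Since $I\le C\min(1,\tau^{-\delta/2})$ and $0<\lambda<\delta$, an integration by
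parts gives $\int(\delta I+2\tau I')d\varpi=\lambda\int I\,d\varpi$. Now let
$A,B$ be as in the lemma. Apply (\ref{ident}) to $A_j$ and $B_j$, integrate
against $d\varpi$, and use the Fatou lemma on the right. We obtain the stated
inequality, with the additional nonnegative term
$$
\int_0^\infty\frac\tau2\int_\Omega\rho\,D(T_{\tau/2}A,T_{\tau/2}B)\,d\varpi(\tau)
$$
on its right side.

If equality holds, then $D(\tilde A,\tilde B)\equiv0$ for some $\tau$, where
$\tilde A=T_{\tau/2}A$ and $\tilde B=T_{\tau/2}B$. By log-convexity,
$\nabla^2\tilde B\ge\nabla\tilde B\otimes\nabla\tilde B/\tilde B$. Therefore
$$
\sum_i\nabla^2\tilde A(h_i,h_i)=0,\qquad
h_i=\tilde B_\zeta\partial_{b_i}-\tilde B_{b_i}\partial_\zeta .
$$
As $\tilde B_\zeta<0$, the $h_i$ span $(\nabla\tilde B)^\perp$, so
$\nabla^2\tilde A$ annihilates this hyperplane. By the log-convexity of
$\tilde A$, the vector $\nabla\tilde A$ is parallel to $\nabla\tilde B$. Thus the
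range of $\nabla^2\tilde A$ lies in $\R\nabla\tilde A$, which means that the
direction of $\nabla\tilde A$ is constant. It follows that $\tilde A$ and
$\tilde B$ are functions of $\zeta-2\re\bar cb$, for some $c\in\F$. Then
$p_{\tau/2}*A^\circ$ and $p_{\tau/2}*B^\circ$ are even about $c$. Taking Fourier
transforms, so are $A^\circ$ and $B^\circ$.
\qed

It remains to bound $\Theta$ from below. The next lemma is what allows $r$ not
to be an integer.

\begin{lem}
Let $\Psi(y)=\sum_ic_ie^{\xi_i\cdot y}$ be a finite sum on a real Euclidean
space, with $c_i>0$. Let $L$ be a differential operator of order at most $d$ with
real constant coefficients. If $\beta\ge d-1$, then $L^2(\Psi^\beta)\ge0$.
\label{power}
\end{lem}

\pf{Lemma \ref{power}}
We may work at $y=0$ and assume $\sum c_i=1$. The functions
$\phi_i(y)=e^{\xi_i\cdot y}/\Psi(y)-1$ vanish at $0$, and $\sum c_i\phi_i=0$. So,
for small $y$ and $y'$,
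$$
\Psi(y+y')^\beta=\Psi(y)^\beta\Psi(y')^\beta\sum_{j\ge0}\binom\beta j
\Big(\sum_ic_i\phi_i(y)\phi_i(y')\Big)^j .
$$
Apply $L_yL_{y'}$ at $y=y'=0$. The left side gives $L^2(\Psi^\beta)(0)$. The
$j$-th term on the right gives
$$
\binom\beta j\sum_{i_1,\dots,i_j}c_{i_1}\cdots c_{i_j}
\big[L(\Psi^\beta\phi_{i_1}\cdots\phi_{i_j})(0)\big]^2 .
$$
This is zero for $j>d$, and $\binom\beta j\ge0$ for $j\le d$.
\qed

We now extend the operation of taking marginals. For a nonzero row $\ell$, let
$\pi_\ell(t,Z)=(\ell t,\ell Z\ell^*)$, which maps $\Omega_d$ into $\Omega$.
Suppose first that $\ell t=t_d$. Write $t=(t',b)$, and let $M'$ be the upper left
$(d-1)\times(d-1)$ block of $M$. Let $\eta$ be a $d\times\frac4\delta$ matrix over
$\F$, whose first $d-1$ rows form $\eta'$ and whose last row is
$(\sqrt\rho,0,\dots,0)$. For $\Phi\in\cS_d$, define
\begin{equation}
R_\ell\Phi=J\big((\det M')^2(\partial)\Phi\big),\qquad
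J\Phi(b,\zeta)=\pi^{2-2d}\iint\Phi(t,tt^*+\eta\eta^*)\,d\eta'dt'.
\label{R}
\end{equation}
For $d=1$ this means $R_\ell\Phi=\Phi$. To evaluate it on a Gaussian, put
$\psi(t)=t^*Mt-2\re\kappa^*t$ and write
\begin{equation}
\min_{t'}\psi(t',b)=\mu|b|^2-2\re\bar\kappa_0b+{\rm const}.
\label{schur}
\end{equation}
Here $\mu^{-1}=\ell M^{-1}\ell^*$. We have
$G(t,tt^*+\eta\eta^*)=e^{-\psi(t)-\tr\eta^*M\eta}$ and
$$
\int e^{-\tr\eta^*M\eta}d\eta'=\pi^{2d-2}(\det M')^{-2}e^{-\mu\rho}.
$$
So $R_\ell G$ is the Gaussian on $\Omega$ whose boundary value is the
$\ell$-marginal of $G^\circ$. For general $\ell$ we define $R_\ell$ by a change of
variables $(t,Z)\mapsto(Ct,CZC^*)$, with the Jacobian factor which keeps this
property.

We also need the Hermitian matrix
$$
\Lambda(\Phi)=\pi^{-2d}\iint\big[((\det M)^2M^{-1})(\partial)\Phi\big]
(t,tt^*+\eta\eta^*)\,d\eta\,dt,
$$
where now all entries of $t$ and $\eta$ are integrated. It satisfies
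$\Lambda(G)=M^{-1}\int G^\circ$. Checking on Gaussians, we find for
$\Phi\in\cS_d$ that $(R_\ell\Phi)^\circ$ is the $\ell$-marginal of $\Phi^\circ$,
and that
\begin{equation}
\int_\Omega R_\ell\Phi=\ell\Lambda(\Phi)\ell^*,\qquad
-\sum_i\tr\big(N_i\,\Lambda(\partial_{N_i}\Phi)\big)=d\int_{\F^d}\Phi^\circ .
\label{trace}
\end{equation}
Here $\{N_i\}$ is an orthonormal basis of the Hermitian matrices, and
$\partial_{N_i}$ acts on $Z$. The differential operator in (\ref{R}) does not
involve $t_d$ or $Z_{dd}$. Hence, for $\phi\in\cS_1$,
\begin{equation}
R_\ell\big(\Phi\cdot(\phi\circ\pi_\ell)\big)=\phi\,R_\ell\Phi .
\label{module}
\end{equation}

For $\epsilon>0$, let $W_\epsilon(y)=e^{-\epsilon y}(1+y)^{-\nu}$. Both
$W_\epsilon$ and $-W_\epsilon'$ are Laplace transforms of positive measures on
$[\epsilon,\infty)$. In the next two lemmas, $e$ runs over a finite measure space,
$\ell_e$ is a bounded family of nonzero rows of length $d$, and all families are
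measurable in $e$.

\begin{lem}
Let $U=\int A_e\circ\pi_{\ell_e}\,de\not\equiv0$, where the $A_e$ are of the form
(\ref{approx}) with a fixed $j$. Let $W$ be $W_\epsilon$ or $-W_\epsilon'$, and
let $\beta\ge d-1$. Then $\Phi=U^\beta W(\tr Z)$ belongs to $\cS_d$, and
$R_\ell\Phi\in\cL$ for every $\ell\ne0$.
\label{marg}
\end{lem}

\pf{Lemma \ref{marg}}
Near $\Omega_d$, the function $U$ is positive and bounded, and each of its
derivatives is $O(U)$. So $\Phi\in\cS_d$. By a change of variables we may assume
$\ell t=t_d$; the function $U$ keeps its form, and the other factor remains a
positive superposition of Gaussians. Fix $\theta$ and $h=(h_b,h_\zeta)$. In the
notation of (\ref{schur}), let
$$
P(M,\kappa)=\det M'\,\big(\theta-\mu h_\zeta+2\re\bar\kappa_0h_b\big).
$$

We claim that $P$ is a polynomial of degree at most $d$, and that for each row
$l$,
\begin{equation}
P(M+\alpha l^*l,\ \kappa+l^*\kappa_1)\quad\mbox{is affine in }
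(\alpha,\kappa_1)\in\R\times\F.
\label{affine}
\end{equation}
To see this, allow $\psi$ to have a constant term, and let
$\Delta_b=\det M'\,\min_{t'}\psi(t',b)$. By the Schur complement formula,
$\Delta_b$ is the determinant of the $d\times d$ Hermitian matrix which represents
$\psi(t',b)$ as a form in $(t',1)$. This matrix depends linearly on $\psi$. The
vectors $(b,|b|^2)$ span $\F\times\R$, so $P$ is a real linear combination of
$\det M'$ and of differences $\Delta_b-\Delta_0$. These do not depend on the
constant term, and the statement on the degree follows. Adding
$\alpha|lt-c|^2$ to $\psi$ changes each of these matrices, and $M'$, by $\alpha$
times a matrix of rank at most one. So $P$ is affine on all lines with direction
$(l^*l,l^*c)$. The multiples of $(1,c)$, $c\in\F$, are dense in $\R\times\F$, and
(\ref{affine}) follows.

For Gaussians, and hence for $\Phi$, we have
$$
(\theta+\partial_h)^2R_\ell\Phi=J\big(P(\partial)^2\Phi\big).
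$$
We show that $P(\partial)^2\Phi\ge0$. It suffices to show
$P(\partial)^2(U^\beta G)\ge0$ at a given point, for a Gaussian $G$. This involves
finitely many derivatives of $U$ at that point, so by approximation we may take
$U$ to be a finite sum $\sum_iB_i\circ\pi_{l_i}$, with $B_i$ smooth, positive and
log-convex. By the chain rule,
$$
P(\partial)^2(U^\beta G)=G\cdot L^2\Big(\sum_iB_i(y_i)\Big)^\beta
\quad\mbox{at }y_i=\pi_{l_i}(t,Z),
$$
where $L$ is a real constant coefficient operator of order at most $d$ in the
independent variables $y_i\in\F\times\R$. By (\ref{affine}), $L$ has order at most
one in each $y_i$. So only the derivatives of $B_i$ up to order two at $y_i$
enter.

Since $\nabla^2\log B_i\ge0$, there is a finitely supported probability measure
with mean $\nabla\log B_i(y_i)$ and covariance $\nabla^2\log B_i(y_i)$. Thus $B_i$
agrees to second order at $y_i$ with a positive combination of real
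exponentials. Replacing $B_i$ by this combination and applying Lemma \ref{power},
we obtain $P(\partial)^2\Phi\ge0$.

So $B=R_\ell\Phi$ satisfies (\ref{lc}). Hence $B\ge0$, and $B+c$ is log-convex for
every $c>0$. Letting $c\to0$, we see that if $B$ vanished at one point it would
vanish identically, whereas $B^\circ>0$. Finally, $B$ decays exponentially in
$\zeta$ by (\ref{R}).
\qed

\begin{lem}
Let $r\ge d$, $A_e\in\cL$ and $u(t)=\int A_e^\circ(\ell_et)\,de$, with
$\int_{\F^d}wu^r<\infty$. Assume that the $\ell_e$-marginal $a_e$ of $wu^{r-1}$
satisfies the hypotheses of Lemma \ref{env}(ii). Then
$$
\delta\int\Theta(\hat a_e,A_e)\,de\ge\frac1r\int_{\F^d}u^r\dv(tw)\,dt .
$$
\label{vertex}
\end{lem}

\pf{Lemma \ref{vertex}}
Let $A_{e,j}$ be given by (\ref{approx}). For large $j$, set
$$
U=\int A_{e,j}\circ\pi_{\ell_e}\,de,\qquad u_j=U^\circ,\qquad
w_\epsilon(t)=W_\epsilon(|t|^2),
$$
$$
\Phi=U^{r-1}W_\epsilon(\tr Z),\qquad\Phi_1=-\tfrac1rU^rW_\epsilon'(\tr Z).
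$$
Then $u_j\le u$, $u_j\to u$, and
$$
-\nabla_Z\big(\tfrac1rU^rW_\epsilon(\tr Z)\big)
=-\int\Phi\cdot(\partial_\zeta A_{e,j}\circ\pi_{\ell_e})\,\ell_e^*\ell_e\,de
+\Phi_1\sum_{i=1}^dl_i^*l_i,
$$
where $l_it=t_i$. By (\ref{trace}) and (\ref{module}),
\begin{equation}
\frac dr\int u_j^rw_\epsilon
=\int\Theta(R_{\ell_e}\Phi,A_{e,j})\,de+\sum_{i=1}^d\int_\Omega R_{l_i}\Phi_1 .
\label{lev}
\end{equation}
By Lemma \ref{marg}, $R_{\ell_e}\Phi\in\cL$. Its boundary value is the marginal
of $w_\epsilon u_j^{r-1}$, which is at most $a_e$. Therefore
$R_{\ell_e}\Phi\le\hat a_e$.

By the same lemma, $B=R_{l_i}\Phi_1$ is convex. For fixed $\zeta$, its mean over
the ball $|b|^2\le\zeta$ is thus at most its mean over the boundary sphere.
Integrating in $\zeta$ gives $\int_\Omega B\le\frac2\delta\int|b|^2B^\circ$. So the
last sum in (\ref{lev}) is at most
$$
\frac2\delta\int|t|^2\Phi_1^\circ
=-\frac1{\delta r}\int u_j^r\,t\cdot\nabla w_\epsilon .
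$$
We arrive at
$$
\frac1r\int u_j^r\dv(tw_\epsilon)\le\delta\int\Theta(\hat a_e,A_{e,j})\,de .
$$
By (\ref{sum}),
$\Theta(\hat a_e,A_{e,j})=\int a_eA_{e,j}^\circ-\Theta(A_{e,j},\hat a_e)$. By
dominated convergence this tends to $\Theta(\hat a_e,A_e)$ for almost every $e$.
It is bounded by $\int a_eA_e^\circ$, whose integral in $e$ is $\int wu^r$. Also
$|\dv(tw_\epsilon)|\le Cw$, with $C$ independent of $\epsilon$. The lemma follows
by letting $j\to\infty$ and then $\epsilon\to0$.
\qed

\pf{Theorem \ref{thmC}}
For $(\sigma,\sigma')\in S\times S'$, let $a$ be the $\ell$-marginal of
$f(\sigma,\cdot)$ and let $a'$ be the $\ell'$-marginal of $g(\sigma',\cdot)$. They
are continuous, and comparable to $(1+|b|)^{\delta(k-1)-N}$ and
$(1+|b|)^{\delta(m-1)-N}$ respectively. So they are integrable, and Lemma
\ref{env}(ii) applies to them. By (\ref{fib}),
$$
u(\sigma,t)=\int_{S'}(\cK\hat a')^\circ(\ell t)\,d\sigma',\qquad
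v(\sigma',s)=\int_S(\cK\hat a)^\circ(\ell's)\,d\sigma,
$$
$$
\mathcal E=\int_{S'}\int wv^r
=\int_{S\times S'}\iint\frac{a(b)a'(b')}{|b-b'|^\lambda}\,db\,db'.
$$
Lemma \ref{edge} gives
\begin{equation}
\lambda\mathcal E\ge\delta\int_{S\times S'}\Theta(\hat a,\cK\hat a')
+\delta\int_{S\times S'}\Theta(\hat a',\cK\hat a).
\label{two}
\end{equation}
Apply Lemma \ref{vertex} to the first term with $\sigma$ fixed, $e=\sigma'$ and
$d=k$, and to the second with $\sigma'$ fixed, $e=\sigma$ and $d=m$. This proves
(\ref{virial}). Equality in (\ref{virial}) forces equality in (\ref{two}), and so
in Lemma \ref{edge} for almost every $(\sigma,\sigma')$.
\qed

\section{Proof of Theorem \ref{thmB}, Theorem \ref{thmA} and
Corollary \ref{corA}}

Throughout this section $q=\frac{\delta n}\lambda$ and $p=\frac q{q-1}$. Let $K_z$
be the operator with kernel $[E,F]^{-z}$, acting in either direction, and let
$K=K_\lambda$.

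\begin{lem}
The operator $K$ is bounded from $L^p$ to $L^q$.
\label{bdd}
\end{lem}

\pf{Lemma \ref{bdd}}
We may assume $k\le m$ and identify $Y$ with $X$ by $F\mapsto F^\perp$. Then $K_z$
is the cosine transform, whose spectrum is computed by \'Olafsson and Pasquale
\cite{OP}. Their result is that $L^2(X)$ is an orthogonal sum of subspaces,
independent of $z$, on each of which $K_z$ is a scalar of the form
$$
\pm\gamma(z)\prod_{i=1}^k\prod_{j=0}^{j_i-1}
\frac{z+2j-\delta(i-1)}{\delta n-z+2j-\delta(i-1)},
$$
with integers $j_1\ge\cdots\ge j_k\ge0$. Since
$2j-\delta(i-1)>-\frac{\delta n}2$, each fraction is holomorphic and of modulus at
most $1$ on the strip $0\le\re z\le\frac{\delta n}2$. So $\gamma(z)^{-1}K_z$
extends to a holomorphic family of contractions of $L^2$ on this strip. For
$\re z=0$ its norm from $L^1$ to $L^\infty$ is $|\gamma(z)|^{-1}$, which has
polynomial growth by (\ref{gamma}). Stein's interpolation theorem \cite{St},
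applied at $z=\lambda$, gives the lemma.
\qed

\begin{lem}
Under the hypotheses of Theorem \ref{thmB}, $u$ and $v$ are smooth and bounded
below by a positive constant.
\label{reg}
\end{lem}

\pf{Lemma \ref{reg}}
The lower bound follows from $[E,F]\le1$. Fix
$0<\epsilon<\min(1,\delta-\lambda)$. For unitary $h$, write $u_h(E)=u(hE)$. Since
$[E,F]$ is Lipschitz,
$$
\big|[hE,F]^{-\lambda}-[E,F]^{-\lambda}\big|
\le C|h-I|^\epsilon\big([hE,F]^{-\lambda-\epsilon}+[E,F]^{-\lambda-\epsilon}\big).
$$
By (\ref{gamma}) and the Schur test,
\begin{equation}
\|(K\phi)_h-K\phi\|_{L^s}\le C|h-I|^\epsilon\|\phi\|_{L^s},
\qquad1\le s\le\infty.
\label{holder}
\end{equation}

We first show that
\begin{equation}
u^{r-1},\ v^{r-1}\in L^{p/\theta}\qquad\mbox{for some }\theta\in(0,1).
\label{gain}
\end{equation}
This is clear if $r<q$. If $r=q$, split $u^{q-1}$ into $\min(u,L)^{q-1}$ and the
remainder. Using (\ref{holder}) for the first part, and Lemma \ref{bdd} with the
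H\"older inequality for the second,
$$
\|v_h-v\|_{L^q}\le C_L|h-I|^\epsilon
+C\|u\mathbf 1_{\{u>L\}}\|_{L^q}^{q-2}\|u_h-u\|_{L^q}.
$$
The same holds with $u$ and $v$ exchanged. Taking $L$ large and adding, we get
$\|u_h-u\|_{L^q}+\|v_h-v\|_{L^q}\le C|h-I|^\epsilon$. So
$u,v\in W^{\epsilon/2,q}$, and (\ref{gain}) follows from the Sobolev embedding.

Fix $0<\alpha<1-\frac\lambda\delta$. Then $\alpha p<1$, and $K$ maps
$L^{1/\alpha}$ to $L^\infty$. If $\theta>\alpha p$, interpolation with Lemma
\ref{bdd} shows that $u,v\in L^{q/\theta'}$, where
$1-\theta'=\frac{1-\theta}{1-\alpha p}$. So (\ref{gain}) holds with $\theta'$ in
place of $\theta$. After finitely many steps $\theta\le\alpha p$, and then $u$ and
$v$ are bounded.

By (\ref{holder}), $K$ maps $L^2$ to $H^{\epsilon/2}$. It commutes with the
Laplacian, so it maps $H^s$ to $H^{s+\epsilon/2}$ for all $s\ge0$. Since
$H^s\cap L^\infty$ is preserved by composition with smooth functions, $u$ and $v$
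lie in every $H^s$.
\qed

\pf{Theorem \ref{thmB}}
For an $n\times k$ matrix $x$ whose columns span $E\in X$, set
$$
u(x)=u(E)\langle x\rangle^{-\lambda},\qquad
f(x)=u(E)^{r-1}\langle x\rangle^{-N},\qquad N=\delta n-\lambda .
$$
Define $v(y)$ and $g(y)$ in the same way. When $r=q$, a matrix $h$ with
$|\det h|=1$ acts on solutions by $(u,v)\mapsto(u(h\,\cdot),v(h\,\cdot))$, because
$E\mapsto hE$ has Jacobian $(\langle x\rangle/\langle hx\rangle)^{\delta n}$. This
gives the last assertion of (i).

\medskip
{\it Step 1. Reduction to (\ref{fib}).} Fix a unit vector, and take it as the last
vector $e_n$ of an orthonormal basis. Let $S$ and $S'$ be the Grassmannians of
$k$-planes and $m$-planes in $\F^{n-1}$. Almost every $E\in X$ is a graph
$\{(\xi,t^*\xi)\ |\ \xi\in\sigma\}$, with $\sigma\in S$ and $t\in\sigma$. If $x'$
is an orthonormal basis of $\sigma$, then $E$ has the basis
$x=\binom{x'}{t^*x'}$, and $\langle x\rangle^2=1+|t|^2$. In these coordinates
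$$
dE=(1+|t|^2)^{-\frac{\delta n}2}\,dt\,d\sigma,
$$
where $d\sigma$ is a finite invariant measure; one sees this by taking $E$ to be
the span of $k$ independent Gaussian vectors. Write $u(\sigma,t)=u(x)$ and
$f(\sigma,t)=f(x)$. Use coordinates $(\sigma',s)$, $s\in\sigma'$, on $Y$ in the
same way. Then $f=wu^{r-1}$ and $g=wv^{r-1}$, with
$\nu=\frac{\delta n-\lambda r}2\ge0$.

Almost all pairs $(\sigma,\sigma')$ are transversal, that is, $\sigma\cap\sigma'$
is a line. For such a pair, $|\det(x,y)|$ is the volume spanned by the first $n-1$
rows, times the distance of the last row from their span. This gives
$$
|\det(x,y)|=|\xi^*t-\xi^*s|,
$$
where $\xi=\xi(\sigma,\sigma')$ is a nonzero vector in $\sigma\cap\sigma'$ of
bounded length. Choosing $\xi$ and the bases measurably, we see that (\ref{sys})
becomes (\ref{fib}), with $\ell t=\xi^*t$ and $\ell's=\xi^*s$. Since
$N>\delta(n-1)$, the hypotheses of Theorem \ref{thmC} follow from Lemma \ref{reg}.

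\medskip
{\it Step 2. Equality holds in (\ref{virial}).} By (\ref{fib}), for $\theta>0$,
$$
\iint f(\sigma,t)u(\sigma,\theta t)\,dt\,d\sigma
=\theta^{-\lambda}\iint g(\sigma',s)v(\sigma',s/\theta)\,ds\,d\sigma'.
$$
The map $t\mapsto\theta t$ is the action of ${\rm diag}(1,\dots,1,\theta)$ on $X$.
So $|t\cdot\nabla u|\le Cu$ by Lemma \ref{reg}, and likewise for $v$.
Differentiating at $\theta=1$,
$$
\lambda\mathcal E=-\frac1r\iint w\,t\cdot\nabla u^r
-\frac1r\iint w\,s\cdot\nabla v^r .
$$
Since $wu^r$ and $wv^r$ decay like $|\cdot|^{-\delta n}$, we may integrate by
parts, and equality in (\ref{virial}) follows. By Theorem \ref{thmC}, for almost
every $(\sigma,\sigma')$ the two marginals $a$ and $a'$ are even about a common
point $b_0$.

\medskip
{\it Step 3. The centers come from one vector.} The graphs of $t$ and $-t$ are at
distance $O(|t|^{-1})$ in $X$. Hence
$|f(\sigma,t)-f(\sigma,-t)|\le C(1+|t|)^{-N-1}$, and
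$$
\bar t(\sigma)=
\frac{\int t\,[f(\sigma,t)-f(\sigma,-t)]\,dt}{2\int f(\sigma,t)\,dt}\in\sigma
$$
is well defined and continuous. Define $\bar s(\sigma')$ from $g$ in the same way.
As $a$ is even about $b_0$ and $a=o(|b|^{-\delta})$,
$$
\xi^*\bar t(\sigma)\int a=\lim_{R\to\infty}\int_{|b|<R}b\,a(b)\,db=b_0\int a .
$$
So $\xi^*\bar t(\sigma)=b_0$, and similarly $\xi^*\bar s(\sigma')=b_0$. Thus
\begin{equation}
\bar t(\sigma)^*\xi=\bar s(\sigma')^*\xi\qquad\forall\ \xi\in\sigma\cap\sigma'.
\label{glue}
\end{equation}
By continuity, (\ref{glue}) holds for all transversal pairs. It then holds for all
pairs, since the transversal ones are dense among those containing a given
$\xi\ne0$.

Consequently the common value in (\ref{glue}) depends only on $\xi$. This
function on $\F^{n-1}$ is linear on every $k$-plane and on every $m$-plane. Either
$\max(k,m)\ge2$ or $n-1=1$, so it is linear. Hence there is $c\in\F^{n-1}$ whose
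orthogonal projections to $\sigma$ and $\sigma'$ are $\bar t(\sigma)$ and
$\bar s(\sigma')$.

For almost every $\sigma$, the marginals of $f(\sigma,\bar t(\sigma)+\cdot)$ are
even for a dense set of lines $\xi\F\subset\sigma$. The Fourier transform of this
function is continuous and is even on each of these lines, so it is even. Thus
$f(\sigma,\cdot)$ is even about $\bar t(\sigma)$, and by continuity this is true
for all $\sigma$. Similarly $g(\sigma',\cdot)$ is even about $\bar s(\sigma')$. By
(\ref{fib}) and (\ref{glue}), $u$ and $v$ have the same symmetries. In other
words, $u(x)$ and $v(y)$ are invariant under the linear map
\begin{equation}
(\xi,\xi_n)\mapsto(\xi,\,2c^*\xi-\xi_n),
\label{refl}
\end{equation}
which sends $e_n$ to $-e_n$ and fixes a hyperplane. If $r<q$, then $\nu>0$, and
$w=f/u^{r-1}$ is even about $\bar t(\sigma)$ for all $\sigma$. In that case $c=0$.

\medskip
{\it Step 4. Conclusion.} Let $\mathcal G$ be the group of matrices $h$ with
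$|\det h|=1$ which preserve $u(x)$ and $v(y)$. By Lemma \ref{reg}, the ratio
$\langle hx\rangle/\langle x\rangle$ is bounded above and below by positive
constants, uniformly for $h\in\mathcal G$. So the same is true of every product of
$k$ singular values of $h$. Since $0<k<n$, the singular values themselves are
bounded above and below, and $\mathcal G$ is compact. It therefore preserves a
positive definite form $H$, which we normalize by $\det H=1$.

A map (\ref{refl}) which preserves $H$ is the $H$-orthogonal reflection along
$e_n$. Since $e_n$ was arbitrary, $\mathcal G$ contains all $H$-orthogonal
reflections. If $r<q$, this is true with $H=I$, by Step 3. These reflections
generate a group which is transitive on $X$ and on $Y$: to map one plane to
another, reflect along the differences of corresponding principal vectors.
Therefore $u(x)\det(x^*Hx)^{\lambda/2}$ and $v(y)\det(y^*Hy)^{\lambda/2}$ are
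constants $c_1$ and $c_2$. This proves (ii).

If $r=q$, then by invariance $(c_1,c_2)$ is itself a solution. So
$c_1=\gamma(\lambda)c_2^{q-1}$ and $c_2=\gamma(\lambda)c_1^{q-1}$, which gives (i).
\qed

\pf{Theorem \ref{thmA}}
Take $m=k$, and let $E_x$ be the span of the columns of $\binom Ix$. With
$\phi(x)=\det(I+x^*x)^{1/2}$, we have
$$
[E_x,E_y]=\frac{|\det(x-y)|}{\phi(x)\phi(y)},\qquad
dE_x=C\phi(x)^{-2\delta k}dx .
$$
So, for a suitable constant $C'$, the function $U(E_x)=C'\phi(x)^\lambda u(x)$ lies
in $L^q(X)$, and (\ref{mat}) says that $(U,U)$ solves (\ref{sys}) with $r=q$. By
Theorem \ref{thmB}(i), the solutions are exactly the functions
$\det\big(\binom Ix^*H\binom Ix\big)^{-\lambda/2}$, where $H>0$ has a fixed
determinant. Completing the square gives the stated form, with
$\det H=\det A\det B$.
\qed

\pf{Corollary \ref{corA}}
Let $n<r<q$ and $r'=\frac r{r-1}$. By (\ref{holder}), $K$ is compact on $L^2$. By
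interpolation with Lemma \ref{bdd}, it is compact from $L^{r'}$ to $L^r$. So the
bilinear form has a nonnegative maximizing pair $(f,g)$ on the unit spheres of
$L^{r'}$. Suitable multiples of $f^{r'-1}$ and $g^{r'-1}$ solve (\ref{sys}), and
are constant by Theorem \ref{thmB}(ii). Hence the maximum is $\gamma(\lambda)$.

Letting $r\to q$ gives the inequality for bounded functions, and then in general
by monotone convergence. A pair giving equality yields a solution of (\ref{sys})
with $r=q$ in the same way, and Theorem \ref{thmB}(i) applies. The converse
follows from invariance.
\qed

\section{Proof of Theorem \ref{thmD}}

For $(\theta,\omega)\in S^1\times S^{n-1}$ with $\phi:=\cos\theta+\omega_1>0$, set
$x=\phi^{-1}(\sin\theta,\omega_2,\dots,\omega_n)$. This is the usual conformal
compactification of Minkowski space, and
$$
|\cos(\theta-\theta')-\omega\cdot\omega'|=\tfrac12\phi\phi'|Q(x-x')|,\qquad
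d\theta\,d\omega=\phi^ndx .
$$
Let $U(\theta)$ have period $\pi$. Then a fixed multiple of $\phi^\lambda U$ solves
(\ref{mink}) if
\begin{equation}
U=k_n*U^{q-1},\qquad
k_n(\theta)=\frac1{|S^{n-1}|}\int_{S^{n-1}}|\cos\theta-\omega_1|^{-\lambda}d\omega,
\label{circle}
\end{equation}
and its $L^q$ norm is a fixed multiple of that of $U$. Here convolutions and norms
are taken on $\R/\pi\mathbb Z$, with total mass one.

For $n\ge3$, $k_n$ is even, positive and continuous. So
$$
\mathcal J(f)=\|f\|_{L^p}^{-2}\int f\,(k_n*f),\qquad p=\frac q{q-1},
$$
has a nonnegative maximizer $f$. A multiple of $f^{p-1}$ is a positive continuous
solution of (\ref{circle}). There is also a positive constant solution. Every
positive solution satisfies $\mathcal J(U^{q-1})=\|U\|_{L^q}^{2-q}$, so it is enough
to show that $\sup\mathcal J>\mathcal J(1)$.

The $L^1(0,2\pi)$ distance between $|\cos\theta-y|^{-\lambda}$ and
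$|\cos\theta|^{-\lambda}$ is an integrable function of $y\in(-1,1)$, and it tends to
$0$ as $y\to0$. As $n\to\infty$, the density of $\omega_1$ tends to $0$ uniformly
outside any neighborhood of $0$. Thus $k_n\to|\cos\theta|^{-\lambda}$ in $L^1$, and
$$
\mu_n:=\frac{\int k_n\cos4\theta}{\int k_n}\ \longrightarrow\
\frac{\lambda(\lambda+2)}{(2-\lambda)(4-\lambda)}>0 .
$$
On the other hand, $p-1=\frac\lambda{n-\lambda}\to0$, and
$$
\frac{\mathcal J(1+\epsilon\cos4\theta)}{\mathcal J(1)}
=1+\frac{\epsilon^2}2\big(\mu_n-(p-1)\big)+o(\epsilon^2).
$$
For large $n$ and small $\epsilon\ne0$ this exceeds $1$, which proves Theorem
\ref{thmD}.
\qed

\end{document}
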